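\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Jac}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\jac}[2]{(\frac{#1}{#2})}

\title[Self-Correlations of the Jacobi Symbol]{Self-Correlations of the
Jacobi Symbol and Linear Equations in Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quadratic residue symbols are expected to behave like random signs, apart
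from the relations forced by periodicity and reciprocity. We prove this for
symbols whose entries are tied together by linear relations. In particular,
self-correlations of the Jacobi symbol of every order, under shifts of both
entries, cancel with a power saving. As a consequence, we count prime
solutions of linear systems of finite complexity with prescribed Legendre
symbols between the primes.
\end{abstract}

\maketitle

\section{Introduction}

The distribution of quadratic residues is among the oldest statistical
questions in number theory. For a fixed prime modulus $p$, patterns of
consecutive residues were studied by Davenport~\cite{Davenport31}. Weil's
bound later showed that each pattern of $k$ signs is taken by
$\jac{m+1}{p}, \ldots, \jac{m+k}{p}$ with frequency tending to $2^{-k}$ as
$p \to \infty$.

When both entries of the symbol vary, the basic tool is a bilinear estimate
going back to Heilbronn~\cite{Heilbronn58}: for some $\delta > 0$ and all
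bounded $f_1, f_2$,
\begin{equation} \label{eq:bilinear}
  \sum_{m,n \leq X} f_1(m) f_2(n) \Jac{m}{n} \ll X^{2-\delta}.
\end{equation}
Here and throughout, $\jac{m}{n}$ denotes the Jacobi symbol when $n$ is
positive and odd, and is $0$ otherwise. The quadratic large sieve of
Heath-Brown~\cite{HeathBrown95} permits any $\delta < \frac{1}{2}$.
Estimates of this type underlie the work of Fouvry and
Kl\"uners~\cite{FouvryKluners07} on $4$-ranks of class groups and that of
Chan, Koymans, and Rome~\cite{CKR25} on soluble conics.

Much less is known once the entries are related additively. Consider
\[
  S(X) := \sum_{m,n \leq X} \Jac{m+a_1}{n+b_1} \cdots \Jac{m+a_k}{n+b_k}.
\]
For fixed $n$, the sum over $m$ is essentially a character sum of length $X$
to a modulus of size $X^k$. The bound of Burgess~\cite{Burgess63} is
non-trivial only for $k \leq 3$. Since the interval of summation does not
begin at the origin, the Riemann hypothesis for Dirichlet $L$-functions is
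not known to help. The method of Graham and Ringrose~\cite{GrahamRingrose90}
treats much shorter sums, but it requires the moduli $n+b_l$ to factor
suitably, and the $n$ for which they do not are too numerous to discard in a
power-saving estimate.

We overcome this by summing along lines in many directions. Each direction
produces its own moduli, and almost every point $(m,n)$ lies on the expected
number of lines whose moduli do factor. Our first theorem is the following.

\begin{theorem} \label{thm:correlations}
Fix $k \geq 1$ and set $\delta_k = (2^{k+6}k)^{-1}$. Let
$(a_1,b_1), \ldots, (a_k,b_k)$ be distinct pairs of integers in $[-X,X]^2$.
Then
\[
  \sum_{m,n \leq X} \prod_{l=1}^k \Jac{m+a_l}{n+b_l} \ll_k X^{2-\delta_k}.
\]
\end{theorem}

This is the analogue of Chowla's conjecture for the two-dimensional array of
Jacobi symbols. It implies that all sign patterns in that array are equally
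common (cf.~Corollary~\ref{cor:patterns}).

Our main application concerns primes. The theorem of Green, Tao, and
Ziegler~\cite{GreenTao10,GTZ12} counts simultaneous prime values of affine
forms, and Leng~\cite{Leng23} obtained an error term that saves any power of
$\log X$. These results do not describe the Legendre symbols \emph{between}
the primes so produced, as the moduli of those symbols are as large as the
primes themselves. We determine their joint distribution.

Write $\dot\psi$ for the linear part of an affine form
$\psi : \Z^d \to \Z$. We say that $\psi$ has \emph{size at most $L$} if the
coefficients of $\dot\psi$ are bounded by $L$ and $|\psi(0)| \leq LX$. If
$\dot\phi$ and $\dot\psi$ are linearly independent, we call $(\phi,\psi)$ an
\emph{independent pair} and define its \emph{axis} to be
\[
  Z(\phi,\psi) := \{ \x \in \Q^d : \phi(\x) = \psi(\x) = 0 \}.
\]
Finally, let $\vartheta(n) = \log n$ when $n$ is an odd prime and
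$\vartheta(n) = 0$ otherwise.

\begin{theorem} \label{thm:primes}
Let $\psi_1, \ldots, \psi_t : \Z^d \to \Z$ be affine forms of size at most
$L$ with pairwise linearly independent linear parts, and let
$K \subset [-X,X]^d$ be a convex body. Let $E$ be a set of pairs $(i,j)$,
$i \neq j$, for which the axes $Z(\psi_i,\psi_j)$ are distinct, and choose a
sign $\varepsilon_{ij}$ for each $(i,j) \in E$. Let $K_\varepsilon$ be the
set of $\x \in K \cap \Z^d$ with
$\jac{\psi_i(\x)}{\psi_j(\x)} = \varepsilon_{ij}$ for all $(i,j) \in E$.
Then, for all $A > 0$,
\[
  \sum_{\x \in K_\varepsilon} \prod_{i=1}^t \vartheta(\psi_i(\x))
  = 2^{-|E|} \beta_\infty \prod_p \beta_p
  + O_{d,t,L,A}\Big( \frac{X^d}{(\log X)^A} \Big).
\]
Here $\beta_\infty$ is the volume of the part of $K$ on which every $\psi_i$
is positive, and $\beta_p$ is $(1-\frac{1}{p})^{-t}$ times the proportion of
$\x \bmod p$ with $p \nmid \psi_1(\x) \cdots \psi_t(\x)$.
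\end{theorem}

The hypothesis on $E$ is necessary, because symbols with a common axis
determine one another (cf.~Remark~\ref{rem:axes}). The forms $x$, $y$, and
$N-x-y$ have the three axes $(0,0)$, $(N,0)$, and $(0,N)$. Taking $K$ to be
the triangle with these vertices refines Vinogradov's three primes theorem.

\begin{corollary} \label{cor:goldbach}
Fix $\varepsilon_1, \varepsilon_2, \varepsilon_3 \in \{\pm 1\}$. Every
sufficiently large odd $N$ is a sum of three primes $p_1+p_2+p_3$ with
\[
  \Jac{p_1}{p_2} = \varepsilon_1, \qquad
  \Jac{p_2}{p_3} = \varepsilon_2, \qquad
  \Jac{p_3}{p_1} = \varepsilon_3,
\]
and asymptotically one eighth of all representations have this property.
\end{corollary}

We also prescribe the symbols between two bounded clusters of primes, and we
find the distribution of $4$-ranks of class groups along linear patterns of
primes (cf.~\S\ref{ssec:further}).

The exponent $\delta_k$ is very small and we have not tried to optimize it.
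When $k=1$, squares contribute terms of size $X^{3/2}$ (cf.~\cite{CFS00}).
We expect that $S(X) \ll_{k,\epsilon} X^{3/2+\epsilon}$ for every $k$, but
this lies far beyond our method.

\section*{Paper Methodology and Outline}

Both theorems come from a multilinear extension of~\eqref{eq:bilinear}.

\begin{theorem} \label{thm:multilinear}
Fix $k \geq 1$ and $t \geq 0$. Let $(\phi_l,\psi_l)$, $1 \leq l \leq k$, be
independent pairs on $\Z^d$ with axes $Z_l$, and suppose that $Z_l \neq Z_1$
for $l > 1$. Let $\lambda_1, \ldots, \lambda_t$ be further affine forms, and
suppose that all of these forms have size at most $L$. Then, for any convex
$K \subset [-X,X]^d$ and any $f_i : \Z \to \mathbb{C}$ with $|f_i| \leq 1$,
\[
  \sum_{\x \in K \cap \Z^d} \prod_{i=1}^t f_i(\lambda_i(\x))
  \prod_{l=1}^k \Jac{\phi_l(\x)}{\psi_l(\x)}
  \ll_{d,k,t,L} X^{d-\delta}, \qquad \delta = 2^{-t}\delta_{2^t k}.
\]
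\end{theorem}

Section~\S\ref{sec:box} records a standard consequence of the
Cauchy--Schwarz inequality. In~\S\ref{sec:lines}, we restrict a Jacobi
symbol to a line, where it becomes periodic modulo a small multiple of a
certain determinant $w$. A similar reduction to Dirichlet characters is used
for spin symbols in~\cite{FIMR13}. The period is longer than the line. If
$w$ has a prime factor of moderate size, however, the symbol splits into two
factors whose periods are shorter than the line. When this happens for all
$k$ symbols, we find cancellation by the $q$-analogue of van der Corput's
method, due to Heath-Brown~\cite{HeathBrown78} and iterated
in~\cite{GrahamRingrose90}.

The main step appears in~\S\ref{sec:directions}. We weight each point by the
number of such factorizations on the lines through it, and we show by
Tur\'an's second moment method~\cite{Turan34} that this weight is nearly
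constant. It can therefore be inserted into the sum at the cost of a
power-saving error. This proves Theorem~\ref{thm:multilinear} for $t=0$, and
with it Theorem~\ref{thm:correlations}.

In~\S\ref{sec:weights}, we remove the functions $f_i$ as in the generalized
von Neumann theorem of~\cite{GreenTao10}. Each removal doubles the number of
symbols, so correlations of high order are needed even for
Corollary~\ref{cor:goldbach}. The applications to primes follow
in~\S\ref{sec:primes}.

\section{Lattice Points and the Box Inequality} \label{sec:box}

Implied constants may depend on $d$, $k$, $t$, and $L$. Sums over a convex
set run over its lattice points, and $|\cdot|$ denotes the supremum norm on
$\Z^d$. Let $\mathcal{C} = [-X,X]^d \cap \Z^d$. If
$\mathcal{A} \subset \Z^d$ is a union of residue classes modulo $q \leq X$
and has density $\rho$, then counting in each class gives
\begin{equation} \label{eq:classes}
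  |\mathcal{A} \cap \mathcal{C}| = \rho |\mathcal{C}| + O(\rho q X^{d-1}).
\end{equation}

Fix $\e_1, \ldots, \e_s \in \Z^d$ and an integer $H \geq 1$. We write $\E$
for the average over $2s$ integers $h_j^0, h_j^1 \in [1,H]$, and for
$\omega \in \{0,1\}^s$ we set
\[
  \bv_\omega := h_1^{\omega_1} \e_1 + \cdots + h_s^{\omega_s} \e_s.
\]

\begin{lemma} \label{lem:box}
Let $s \geq 1$ and $X \geq 1$, and suppose that $H|\e_j| \leq \eta X$ for
all $j$, where $\eta \leq 1$. Let $F : \Z^d \to [-1,1]$, and let
$G_j : \Z^d \to \mathbb{C}$ satisfy $|G_j| \leq 1$ and
$G_j(\x+\e_j) = G_j(\x)$. For any convex $K \subset [-X,X]^d$,
\[
  \frac{1}{X^d} \sum_{\x \in K} F(\x) \prod_{j=1}^s G_j(\x)
  \ll_s \eta + \Big| \frac{1}{X^d} \, \E \sum_{\x \in K}
  \prod_{\omega \in \{0,1\}^s} F(\x + \bv_\omega) \Big|^{2^{-s}}.
\]
\end{lemma}

\begin{proof}
A line parallel to a coordinate axis meets $K$ in an interval. Translating
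$K$ by a coordinate vector therefore changes the sum at left by
$O(X^{d-1})$. It follows that we may replace $\x$ by
$\x + h_1\e_1 + \cdots + h_s\e_s$ in the summand and average over
$h_j \in [1,H]$, with an error of $O_s(\eta X^d)$.

For fixed $\x$, the factor $G_j$ is now independent of $h_j$. By $s$
applications of Cauchy--Schwarz (cf.~\cite[Appendix B]{GreenTao10}), the
average over the $h_j$ has absolute value at most
$(\E \prod_\omega F(\x+\bv_\omega))^{2^{-s}}$, and the quantity in
parentheses is non-negative. H\"older's inequality in $\x$ completes the
proof.
\end{proof}

\section{Jacobi Symbols Along Lines} \label{sec:lines}

We first describe the restriction of a single symbol to a line.

\begin{lemma} \label{lem:split}
Let $a,b,\alpha,\beta$ be integers with $\beta \neq 0$ and
$w := a\beta - b\alpha \neq 0$. Let $p \nmid 2\beta$ be a prime dividing
$w$. There is a function $G : \Z \to \{0,\pm 1\}$ of period $4|\beta w|/p$
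such that
\[
  \Jac{a+\alpha n}{b+\beta n} = \Jac{b+\beta n}{p} G(n)
  \qquad \text{whenever } b + \beta n > 0.
\]
\end{lemma}

\begin{proof}
Let $g = \gcd(b,\beta)$. If $g$ is even, take $G=0$. Otherwise, write
$b = gb'$, $\beta = g\beta'$, and $w = gpw'$; the last is possible because
$g \mid w$ and $p \nmid g$. The integer $m = b' + \beta' n$ is coprime to
$\beta'$, and
\[
  \beta'(a + \alpha n) = \alpha m + pw'.
\]
Hence, for $m$ positive and odd, quadratic reciprocity gives
\[
  \Jac{a+\alpha n}{m} = \Jac{\beta' p w'}{m}
  = \Jac{m}{p} \cdot (-1)^{\frac{(p-1)(m-1)}{4}} \Jac{\beta' w'}{m}.
\]
The product of the last two factors equals $\chi(m)$ for a real Dirichlet
character $\chi$ modulo $4|\beta' w'|$. As $\chi$ vanishes on even integers,
the identity in the lemma holds for all $m>0$ with
\[
  G(n) = \Jac{g}{p} \Jac{a+\alpha n}{g} \chi(b' + \beta' n).
\]
Both $g$ and $4|\beta' w'|$ divide $4|\beta w|/p = 4g^2|\beta' w'|$.
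\end{proof}

The next lemma is a simple form of the $q$-van der Corput method.

\begin{lemma} \label{lem:vdc}
Let $p \nmid 2\beta$ be prime. Let $G_1, \ldots, G_s : \Z \to [-1,1]$ have
periods $u_1, \ldots, u_s$, none divisible by $p$. Suppose that the integer
$H \geq 1$ satisfies
\[
  H^2 \leq p \leq Y/H, \qquad H^2 u_j \leq Y \quad (1 \leq j \leq s).
\]
Then, for any $b \in \Z$ and any interval $I \subset [-Y,Y]$,
\[
  \sum_{n \in I} \Jac{b+\beta n}{p} \prod_{j=1}^s G_j(n)
  \ll_s Y H^{-2^{-s}}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:box} with $d=1$, $X=Y$, $\e_j = u_j$, and $\eta = 1/H$.
It suffices to show that
\begin{equation} \label{eq:vdc-goal}
  \E \sum_{n \in I} \Jac{P(n)}{p} \ll_s \frac{Y}{H}, \qquad
  P(n) := \prod_{\omega} \big(b + \beta(n + \bv_\omega)\big).
\end{equation}
Suppose that $\omega_j = 1$. As $p \nmid u_j$ and $H \leq p$, the congruence
$\bv_\omega \equiv \bv_0 \bmod p$ holds for at most one value of $h_j^1$
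when the other variables are fixed. Thus, outside a proportion $2^s/H$ of
the average, $P$ has a simple root modulo $p$. In that case Weil's bound
(cf.~\cite[Chapter 11]{IwaniecKowalski04}) shows that the sum of
$\jac{P(n)}{p}$ over a full period is at most $2^s\sqrt{p}$ in absolute
value. The sum over $I$ is then $O_s(Y/\sqrt{p} + p) = O_s(Y/H)$, which
proves~\eqref{eq:vdc-goal}.
\end{proof}

\section{Averaging over Directions} \label{sec:directions}

In this section, we prove the case $t=0$ of Theorem~\ref{thm:multilinear}.
Define
\begin{equation} \label{eq:F}
  F(\x) := \prod_{l=1}^k \Jac{\phi_l(\x)}{\psi_l(\x)}.
\end{equation}

\begin{proposition} \label{prop:unweighted}
Under the hypotheses of Theorem~\ref{thm:multilinear}, we have
\[
  \sum_{\x \in K} F(\x) \ll X^{d-\delta_k}.
\]
\end{proposition}

We may assume that $X$ is large, and we fix the parameters
\[
  R = X^{1/(4k)}, \qquad B = \lfloor R^{1/8} \rfloor, \qquad H = B^2.
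\]

\subsection{Directions and Their Moduli}

For $\bu, \bu' \in \Z^d$, let
\[
  D_l = \dot\phi_l(\bu) \dot\psi_l(\bu') - \dot\phi_l(\bu') \dot\psi_l(\bu).
\]
Since each pair is independent, $D_1 \cdots D_k$ is a non-zero polynomial in
$(\bu,\bu')$ of degree $2k$. Fix $\bu, \bu' \in \{0, \ldots, 2k\}^d$ at
which it does not vanish. For each integer $r \in [1,B]$, define the
direction $\e_r = \bu + r\bu'$ and set
\[
  \alpha_{l,r} = \dot\phi_l(\e_r), \qquad
  \beta_{l,r} = \dot\psi_l(\e_r), \qquad
  w_{l,r} = \beta_{l,r} \phi_l - \alpha_{l,r} \psi_l.
\]
The affine form $w_{l,r}$ is constant on each line $\x + \Z\e_r$, where it
equals the determinant in Lemma~\ref{lem:split}. Note that $\alpha_{l,r}$,
$\beta_{l,r}$, and the coefficients of $\dot w_{l,r}$ are $O(B)$, and that
$w_{l,r} \ll BX$ on $\mathcal{C}$.

For $r \neq r'$, we have
$\alpha_{l,r}\beta_{l,r'} - \alpha_{l,r'}\beta_{l,r} = (r'-r)D_l$, a
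non-zero integer of size $O(B)$. This has two consequences:
\begin{enumerate}
  \item[a.] the common zero set of $w_{l,r}$ and $w_{l,r'}$ in $\Q^d$ is
  $Z_l$;
  \item[b.] $\dot w_{l,r}$ and $\dot w_{l,r'}$ are linearly independent
  modulo every prime $p>R$.
\end{enumerate}

Let $\mathcal{D}$ be the set of $r \in [1,B]$ such that $\beta_{l,r} \neq 0$
for all $l$ and such that $w_{l,r}$ is not proportional to $w_{1,r}$ for any
$l>1$. Each $\beta_{l,r}$ vanishes for at most one $r$, as $D_l \neq 0$. If
$w_{l,r}$ and $w_{1,r}$ were proportional for two values of $r$, then (a)
would give $Z_l = Z_1$. Hence $|\mathcal{D}| \geq B - 2k$.

\subsection{A Nearly Constant Weight}

For $1 \leq l \leq k$, let $\mathcal{P}_l$ be the set of primes in
$(2^l R, 2^{l+1}R]$. These sets are disjoint. Define
\[
  \nu_r(\x) := \prod_{l=1}^k
    \#\{ p \in \mathcal{P}_l : p \mid w_{l,r}(\x) \}, \qquad
  \mu := \prod_{l=1}^k \sum_{p \in \mathcal{P}_l} \frac{1}{p}
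    \asymp (\log X)^{-k}.
\]
A non-zero integer of size $X^{O(1)}$ has $O(1)$ prime factors exceeding
$R$. For $\x \in \mathcal{C}$, it follows that
\begin{equation} \label{eq:nu-bound}
  \nu_r(\x) \ll 1 \qquad \text{if } w_{1,r}(\x) \cdots w_{k,r}(\x) \neq 0.
\end{equation}
The remaining $O(X^{d-1})$ points of $\mathcal{C}$ have
$\nu_r(\x) \ll R^k = X^{1/4}$.

\begin{lemma} \label{lem:variance}
Let $\nu = |\mathcal{D}|^{-1} \sum_{r \in \mathcal{D}} \nu_r$. Then
\[
  \sum_{\x \in \mathcal{C}} (\nu(\x) - \mu)^2 \ll \frac{X^d}{B}.
\]
\end{lemma}

\begin{proof}
Fix $r \neq r'$ and primes $p_l, p_l' \in \mathcal{P}_l$, and let
$q = \prod_l p_l p_l' \ll X^{1/2}$. The conditions
\[
  p_l \mid w_{l,r}(\x), \qquad p_l' \mid w_{l,r'}(\x)
  \qquad (1 \leq l \leq k)
\]
define a union of classes modulo $q$ of density $1/q$. This follows from the
Chinese remainder theorem and (b), which also covers the case $p_l = p_l'$.
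We apply~\eqref{eq:classes} and sum over the $O(X^{1/2})$ choices of primes
to obtain
\[
  \sum_{\x \in \mathcal{C}} \nu_r(\x) \nu_{r'}(\x)
  = \mu^2 |\mathcal{C}| + O(X^{d-\frac{1}{2}}).
\]
In the same way,
$\sum_{\mathcal{C}} \nu_r = \mu|\mathcal{C}| + O(X^{d-1/2})$. Therefore
$\sum_{\mathcal{C}} (\nu_r - \mu)(\nu_{r'} - \mu) \ll X^{d-1/2}$ for
$r \neq r'$. For $r = r'$, this sum is $O(X^d)$ by~\eqref{eq:nu-bound} and
the sentence following it. Averaging over $r, r' \in \mathcal{D}$ proves the
lemma.
\end{proof}

\subsection{Exceptional Points}

Fix $r \in \mathcal{D}$ and abbreviate $w_l = w_{l,r}$. We call $\x$
\emph{exceptional} if some $w_l(\x)$ is zero, or if some
$p \in \mathcal{P}_1$ satisfies $p \mid w_1(\x)$ and
$p^2 \mid w_1(\x) \cdots w_k(\x)$.

\begin{lemma} \label{lem:exceptional}
The sum of $\nu_r(\x)$ over exceptional $\x \in \mathcal{C}$ is $O(X^d/R)$.
\end{lemma}

\begin{proof}
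Points at which some $w_l$ vanishes contribute $O(X^{d-3/4})$.
By~\eqref{eq:nu-bound}, it suffices to count the others, which we do
using~\eqref{eq:classes}. The condition $p^2 \mid w_1(\x)$ has density
$p^{-2}$ by (b). Summing over $p \in \mathcal{P}_1$ gives $O(X^d/R)$ points.

Now suppose that $p$ divides $w_1(\x)$ and $w_l(\x)$ for some $l>1$. If
$\dot w_1$ and $\dot w_l$ are linearly independent over $\Q$, then they
remain so modulo $p$, because their $2 \times 2$ minors are $O(B^2)$ and
$p > B^8$. The density is again $p^{-2}$. Otherwise, there are non-zero
integers $c, c' \ll B$ for which $cw_1 - c'w_l$ is constant. This constant
is $O(B^2X)$, and it is non-zero because $r \in \mathcal{D}$. As $p$ must
divide it, only $O(1)$ primes $p$ occur, and each accounts for $O(X^d/R)$
points.
\end{proof}

\subsection{Estimation of the Weighted Sums}

\begin{lemma} \label{lem:one-direction}
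For each $r \in \mathcal{D}$, we have
\[
  \sum_{\x \in K} \nu_r(\x) F(\x) \ll X^d B^{-2^{-k}}.
\]
\end{lemma}

\begin{proof}
Partition $\Z^d$ into lines $\x_0 + \Z\e_r$. Both $\nu_r$ and the property
of being exceptional are constant on each line. By
Lemma~\ref{lem:exceptional}, we need only consider non-exceptional lines
with $\x_0 \in \mathcal{C}$ and $\nu_r(\x_0) \neq 0$.

On such a line, choose $p_l \in \mathcal{P}_l$ dividing $w_l(\x_0)$ for each
$l$. Let $Y = 2X/|\e_r|$, so that $Y \gg X/B$. The integers $n$ for which
$\x = \x_0 + n\e_r$ lies in $K$ and every $\psi_l(\x)$ is positive form an
interval $I \subset [-Y,Y]$, and $F$ vanishes at the other points of the
line in $K$. Since $0 < 2|\beta_{l,r}| < p_l$, Lemma~\ref{lem:split} applies
to each of the $k$ symbols. For $n \in I$, it gives
\[
  F(\x_0 + n\e_r) = \Jac{\psi_1(\x_0) + \beta_{1,r} n}{p_1}
  G_1(n) \cdots G_{k+1}(n).
\]
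Here $G_l$ has period
\[
  u_l = \frac{4|\beta_{l,r} w_l(\x_0)|}{p_l} \ll \frac{B^2X}{R}
  \leq \frac{X}{B^6} \qquad (1 \leq l \leq k),
\]
while $G_{k+1}$ collects the Legendre symbols modulo $p_2, \ldots, p_k$ and
has period $u_{k+1} = p_2 \cdots p_k \ll X^{1/4}$.

As the line is not exceptional, $p_1$ divides none of these periods. With
$H = B^2$ and $X$ large, we also have $H^2u_l \leq Y$ for $l \leq k+1$ and
$H^2 \leq p_1 \leq Y/H$. Lemma~\ref{lem:vdc}, with $s = k+1$, therefore
bounds the sum of $F$ along the line by
\[
  O\big(Y H^{-2^{-k-1}}\big) = O\big(Y B^{-2^{-k}}\big).
\]

Each line that meets $\mathcal{C}$ contains a point $\x \in \mathcal{C}$
with $\x - \e_r \notin \mathcal{C}$, so there are $O(|\e_r|X^{d-1})$ such
lines. Summing over them and using~\eqref{eq:nu-bound} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unweighted}]
By Cauchy--Schwarz and Lemmas~\ref{lem:variance}
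and~\ref{lem:one-direction},
\[
  \mu \sum_{\x \in K} F(\x)
  = \frac{1}{|\mathcal{D}|} \sum_{r \in \mathcal{D}} \sum_{\x \in K}
    \nu_r(\x) F(\x) + O\big(X^d B^{-\frac{1}{2}}\big)
  \ll X^d B^{-2^{-k}}.
\]
Since $B \asymp X^{1/(32k)}$, the right side is $O(X^{d-2\delta_k})$. It
remains to divide by $\mu \gg (\log X)^{-k}$.
\end{proof}

\subsection{Application to Self-Correlations}

The pair $(m+a_l, n+b_l)$ has the single point $(-a_l,-b_l)$ as its axis.
Theorem~\ref{thm:correlations} is thus a special case of
Proposition~\ref{prop:unweighted}. The proposition also allows repetitions
among the later symbols, which lets us count sign patterns.

\begin{corollary} \label{cor:patterns}
In the setting of Theorem~\ref{thm:correlations}, let $\mathcal{N}$ be the
set of $(m,n) \in [1,X]^2$ at which none of the symbols
$s_l = \jac{m+a_l}{n+b_l}$ vanishes. Each $\varepsilon \in \{\pm 1\}^k$
equals $(s_1, \ldots, s_k)$ at
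$2^{-k}|\mathcal{N}| + O_k(X^{2-\delta_{2k}})$ points of $\mathcal{N}$.
\end{corollary}

\begin{proof}
Expand the indicator function $2^{-k}\prod_l (s_l^2 + \varepsilon_l s_l)$.
The term $\prod_l s_l^2$ gives the main term. Every other term is a product
of at most $2k$ symbols, one of which occurs exactly once, so
Proposition~\ref{prop:unweighted} applies.
\end{proof}

\section{Inserting Arbitrary Weights} \label{sec:weights}

We now pass to $t \geq 1$, using the uniformity of
Proposition~\ref{prop:unweighted} in the constant terms of the forms.

\begin{proof}[Proof of Theorem~\ref{thm:multilinear}]
The axis $Z_1$ is a translate of $V = \ker\dot\phi_1 \cap \ker\dot\psi_1$,
which has dimension $d-2$. Since $\ker\dot\lambda_i$ has dimension at least
$d-1$, we may choose $\e_i \in \Z^d$ with $\dot\lambda_i(\e_i) = 0$ and
$\e_i \notin V$. There are only $O(1)$ possibilities for the linear parts of
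our forms, so we may take $|\e_i| \ll 1$.

Apply Lemma~\ref{lem:box} with $s=t$, $H = \lfloor \sqrt{X} \rfloor$,
$G_i = f_i \circ \lambda_i$, and $F$ as in~\eqref{eq:F}. The sum in the
theorem is then
\begin{equation} \label{eq:after-box}
  \ll X^{d-\frac{1}{2}} + X^d \Big| \frac{1}{X^d} \, \E \sum_{\x \in K}
  \prod_{\omega \in \{0,1\}^t} F(\x + \bv_\omega) \Big|^{2^{-t}}.
\end{equation}
The product consists of $2^tk$ symbols. They are attached to independent
pairs of forms of size $O(1)$, with axes $Z_l - \bv_\omega$.

Consider the coincidence $Z_l - \bv_\omega = Z_1 - \bv_0$, where
$(l,\omega) \neq (1,0)$. It cannot occur for $\omega = 0$, by hypothesis. If
$\omega_i = 1$, then it occurs for at most one value of $h_i^1$ when the
other variables are fixed. Indeed, two values would make $Z_1$ invariant
under a non-zero multiple of $\e_i$, contrary to $\e_i \notin V$.

Outside a proportion $O(1/H)$ of the average, the axis $Z_1 - \bv_0$
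therefore differs from all the others, and
Proposition~\ref{prop:unweighted} applies with $2^tk$ in place of $k$. The
expression in absolute values in~\eqref{eq:after-box} is thus
$O(X^{-\delta_{2^tk}})$, and the theorem follows.
\end{proof}

\section{Applications to Primes} \label{sec:primes}

We require one external result. By~\cite[Theorem 5]{Leng23}, which rests on
the inverse theorem of Leng, Sah, and Sawhney~\cite{LSS24}, any $\psi_i$ and
$K$ as in Theorem~\ref{thm:primes} satisfy
\begin{equation} \label{eq:leng}
  \sum_{\x \in K} \prod_{i=1}^t \Lambda(\psi_i(\x))
  = \beta_\infty \prod_p \beta_p + O_{d,t,L,A}\big(X^d (\log X)^{-A}\big),
\end{equation}
where $\Lambda$ is the von Mangoldt function, extended by zero to
non-positive integers. The implied constant is ineffective.

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Write $\Theta(\x) = \prod_i \vartheta(\psi_i(\x))$. Each $\psi_i$ takes any
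given value at $O(X^{d-1})$ points of $\mathcal{C}$. Replacing $\Lambda$ by
$\vartheta$ therefore changes~\eqref{eq:leng} by
$O(X^{d-1/2}(\log X)^t)$.

Only $O(X^{d-1})$ points have $\psi_i(\x) = \psi_j(\x)$ for some $i \neq j$.
At every other point with $\Theta(\x) \neq 0$, the $\psi_i(\x)$ are distinct
odd primes and the symbols between them are $\pm 1$. Up to an error of
$O(X^{d-1}(\log X)^t)$, the sum in the theorem thus equals
\[
  \sum_{\x \in K} \Theta(\x) \prod_{(i,j) \in E} \frac{1}{2}
  \Big( 1 + \varepsilon_{ij} \Jac{\psi_i(\x)}{\psi_j(\x)} \Big).
\]
Expand the product. The empty subset of $E$ gives the main term,
by~\eqref{eq:leng}. Any other subset gives a product of symbols with
distinct axes. Since $\vartheta \ll \log X$ on the relevant range,
Theorem~\ref{thm:multilinear} with $\lambda_i = \psi_i$ bounds its
contribution by $O(X^{d-\delta}(\log X)^t)$ for some
$\delta = \delta(t) > 0$.
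\end{proof}

\begin{remark} \label{rem:axes}
Write $p_i = \psi_i(\x)$. If $\psi_h$, $\psi_i$, and $\psi_j$ vanish on a
common axis, then $c\psi_h = a\psi_i + b\psi_j$ for some non-zero integers
$a,b,c \ll 1$. Hence
\[
  \Jac{p_h}{p_j} = \Jac{ac}{p_j} \Jac{p_i}{p_j}
  \qquad \text{for primes } p_j \nmid 2c.
\]
Together with reciprocity, this shows that two symbols with the same axis
determine each other once $\x$ is fixed modulo a bounded integer. Applying
Theorem~\ref{thm:primes} within each such residue class gives the joint
distribution of all the symbols $\jac{p_i}{p_j}$. For primes in arithmetic
progression there is a single axis, and so a single free sign. \hfill //
\end{remark}

\subsection{Prime Clusters and Class Groups} \label{ssec:further}

Because Theorem~\ref{thm:multilinear} saves a power of $X$ for arbitrary
weights, it applies even to patterns of primes for which no asymptotic
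formula is known.

\begin{corollary} \label{cor:clusters}
For every $M \geq 1$, there are integers $h_1 < \cdots < h_M$ with the
following property. For any $M \times M$ matrix of signs
$(\varepsilon_{ij})$, there are infinitely many pairs $(m,n)$ such that all
$m+h_i$ and $n+h_j$ are prime and
\[
  \Jac{m+h_i}{n+h_j} = \varepsilon_{ij} \qquad (1 \leq i,j \leq M).
\]
\end{corollary}

\begin{proof}
By Maynard~\cite[Theorem 3.1]{Maynard16}, there is a finite set
$\mathcal{H} \subset \Z$ such that, for all large $X$, there are
$\gg X(\log X)^{-|\mathcal{H}|}$ integers $n \in [1,X]$ for which
$n + \mathcal{H}$ contains at least $M$ primes. By the pigeonhole principle,
we can find $h_1 < \cdots < h_M$ in $\mathcal{H}$ such that the set
$\mathcal{A}$ of $n \in [1,X]$ with every $n+h_i$ an odd prime satisfies
$|\mathcal{A}| \gg X(\log X)^{-|\mathcal{H}|}$ for arbitrarily large $X$.

The $M^2$ axes $(-h_i,-h_j)$ are distinct. Expanding as in the previous
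proof, with the weights $1_\mathcal{A}(m)$ and $1_\mathcal{A}(n)$, we find
$2^{-M^2}|\mathcal{A}|^2 + O(X^{2-\delta})$ suitable pairs in
$\mathcal{A} \times \mathcal{A}$, for some $\delta = \delta(M) > 0$.
\end{proof}

Gerth~\cite{Gerth84} computed the distribution of $4$-ranks of class groups
of quadratic fields with a fixed number of ramified primes, in terms of
random matrices over $\mathbb{F}_2$. The same description holds when the
ramified primes lie in a linear pattern.

\begin{corollary} \label{cor:gerth}
In Theorem~\ref{thm:primes}, suppose that $t \geq 2$, that the axes
$Z(\psi_i,\psi_j)$ with $i<j$ are distinct, that every $\psi_i$ is
identically $1 \bmod 4$, and that $\beta_\infty \prod_p \beta_p \gg X^d$.
Choose $\x \in K$ with probability proportional to $\Theta(\x)$. As
$X \to \infty$, the $4$-rank of the narrow class group of
$\Q(\sqrt{\psi_1(\x) \cdots \psi_t(\x)})$ converges in distribution to the
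corank of a uniformly random symmetric $(t-1) \times (t-1)$ matrix over
$\mathbb{F}_2$.
\end{corollary}

\begin{proof}
The primes $p_i = \psi_i(\x)$ are distinct with probability $1-o(1)$. Let
$\mathcal{R}$ be the $t \times t$ matrix over $\mathbb{F}_2$ with zero row
sums and with $(-1)^{\mathcal{R}_{ij}} = \jac{p_i}{p_j}$ for $i \neq j$. It
is symmetric, since $p_i \equiv 1 \bmod 4$. By R\'edei's
theorem~\cite{Redei34}, the $4$-rank equals
$t - 1 - \operatorname{rank}\mathcal{R}$. Deleting the last row and column
preserves the rank and identifies such matrices bijectively with the
symmetric matrices of size $t-1$. Theorem~\ref{thm:primes}, with
$E = \{(i,j) : i<j\}$, shows that these are asymptotically equally likely.
\end{proof}

\begin{thebibliography}{FIMR13}

\bibitem[Bur63]{Burgess63}
D.~A. Burgess.
\newblock On character sums and $L$-series. II.
\newblock {\em Proc. London Math. Soc. (3)}, 13:524--536, 1963.

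\bibitem[CFS00]{CFS00}
J.~B. Conrey, D.~W. Farmer, and K.~Soundararajan.
\newblock Transition mean values of real characters.
\newblock {\em J. Number Theory}, 82:109--120, 2000.

\bibitem[CKR25]{CKR25}
S.~Chan, P.~Koymans, and N.~Rome.
\newblock Serre's problem for multiple conics.
\newblock arXiv:2504.21792, 2025.

\bibitem[Dav31]{Davenport31}
H.~Davenport.
\newblock On the distribution of quadratic residues (mod $p$).
\newblock {\em J. London Math. Soc.}, 6:49--54, 1931.

\bibitem[FIMR13]{FIMR13}
J.~B. Friedlander, H.~Iwaniec, B.~Mazur, and K.~Rubin.
\newblock The spin of prime ideals.
\newblock {\em Invent. Math.}, 193:697--749, 2013.

\bibitem[FK07]{FouvryKluners07}
\'E.~Fouvry and J.~Kl\"uners.
\newblock On the $4$-rank of class groups of quadratic number fields.
\newblock {\em Invent. Math.}, 167:455--513, 2007.

\bibitem[Ger84]{Gerth84}
F.~Gerth III.
\newblock The $4$-class ranks of quadratic fields.
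\newblock {\em Invent. Math.}, 77:489--515, 1984.

\bibitem[GR90]{GrahamRingrose90}
S.~W. Graham and C.~J. Ringrose.
\newblock Lower bounds for least quadratic non-residues.
\newblock In {\em Analytic Number Theory}, volume~85 of {\em Progr. Math.},
  pages 269--309. Birkh\"auser, 1990.

\bibitem[GT10]{GreenTao10}
B.~Green and T.~Tao.
\newblock Linear equations in primes.
\newblock {\em Ann. of Math. (2)}, 171:1753--1850, 2010.

\bibitem[GTZ12]{GTZ12}
B.~Green, T.~Tao, and T.~Ziegler.
\newblock An inverse theorem for the Gowers $U^{s+1}[N]$-norm.
\newblock {\em Ann. of Math. (2)}, 176:1231--1372, 2012.

\bibitem[HB78]{HeathBrown78}
D.~R. Heath-Brown.
\newblock Hybrid bounds for Dirichlet $L$-functions.
\newblock {\em Invent. Math.}, 47:149--170, 1978.

\bibitem[HB95]{HeathBrown95}
D.~R. Heath-Brown.
\newblock A mean value estimate for real character sums.
\newblock {\em Acta Arith.}, 72:235--275, 1995.

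\bibitem[Hei58]{Heilbronn58}
H.~Heilbronn.
\newblock On the averages of some arithmetical functions of two variables.
\newblock {\em Mathematika}, 5:1--7, 1958.

\bibitem[IK04]{IwaniecKowalski04}
H.~Iwaniec and E.~Kowalski.
\newblock {\em Analytic Number Theory}, volume~53 of {\em Colloquium
  Publications}.
\newblock American Mathematical Society, 2004.

\bibitem[Len23]{Leng23}
J.~Leng.
\newblock Efficient equidistribution of nilsequences.
\newblock arXiv:2312.10772.

\bibitem[LSS24]{LSS24}
J.~Leng, A.~Sah, and M.~Sawhney.
\newblock Quasipolynomial bounds on the inverse theorem for the Gowers
  $U^{s+1}[N]$-norm.
\newblock arXiv:2402.17995, 2024.

\bibitem[May16]{Maynard16}
J.~Maynard.
\newblock Dense clusters of primes in subsets.
\newblock {\em Compos. Math.}, 152:1517--1554, 2016.

\bibitem[R\'ed34]{Redei34}
L.~R\'edei.
\newblock Arithmetischer Beweis des Satzes \"uber die Anzahl der durch vier
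  teilbaren Invarianten der absoluten Klassengruppe im quadratischen
  Zahlk\"orper.
\newblock {\em J. Reine Angew. Math.}, 171:55--60, 1934.

\bibitem[Tur34]{Turan34}
P.~Tur\'an.
\newblock On a theorem of Hardy and Ramanujan.
\newblock {\em J. London Math. Soc.}, 9:274--276, 1934.

\end{thebibliography}

\end{document}
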